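# A strong Feller Wasserstein diffusion in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a diffusion on the probability measures over any closed Riemannian manifold, and on $\mathcal P_2(\mathbb R^d)$, whose square field is exactly the Wasserstein metric. It starts from every measure. It is the pathwise unique strong solution of a Dean–Kawasaki equation with space-time white noise and an explicit corrective drift. Its semigroup maps bounded functions to Lipschitz functions at rate $t^{-\gamma}$, with $\gamma$ as close to $1/2$ as we wish, and it is uniformly exponentially ergodic. On closed manifolds we also prove Varadhan's formula for $W_2$, and restore uniqueness for McKean–Vlasov equations and mean field games whose coefficients are only measurable in the measure.

## 1. Introduction

### 1.1 The problem and previous results

For a cylinder function $F(\mu)=f(\mu(\phi_1),\dots,\mu(\phi_n))$ put
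$$DF(\mu)=\sum_i\partial_if\,\nabla\phi_i,\qquad \Gamma(F)(\mu)=\int|DF(\mu)|^2\,d\mu .$$
A measure-valued diffusion has *square field* $\Gamma$ if $d\langle F(\mu)\rangle_t=\Gamma(F)(\mu_t)\,dt$. Formally, its noise is the Dean–Kawasaki noise $\operatorname{div}(\sqrt\mu\,dW)$.

Wang [1, §1.2] poses the problem of constructing Brownian motion on $\mathcal P_2(\mathbb R^d)$ or, more generally, diffusions with square field $\Gamma$. His processes have this square field only on Dirac masses. A singular drift is unavoidable. With a bounded transport drift there is no solution [3], and with the drift $\alpha\Delta\mu$ the only solutions are finite particle systems [2]. The well-posedness theory of [13] uses coloured noise.

The best previous results fall into two groups.

*Processes with square field $\Gamma$.* In dimension one there are the constructions of von Renesse–Sturm [4] and Konarovskyi–von Renesse [5], both with Varadhan-type formulas. In higher dimension, Dello Schiavo [6] constructs purely atomic processes whose atoms keep their masses. Ren–Wang [7] and, with a relaxed form, Sturm [8] use Dirichlet forms, which determine a process only outside an exceptional set of initial points. To my knowledge, none of these processes is known to be strong Feller on the Wasserstein space.

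*Processes with smoothing.* Certain Fleming–Viot semigroups are strong Feller [9], but the known Lipschitz bound blows up exponentially as $t\to0$. Delarue and Hammersley [10] obtain an integrable blow-up on $\mathcal P_2(\mathbb R)$. Their process does not have square field $\Gamma$, and they leave $d\ge2$ open. The application to mean field games [11] and the recent extension with idiosyncratic noise [12] are also one-dimensional.

We obtain both properties for one process, in every dimension.

### 1.2 Results

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$, with normalised volume $m$. Let $A=-\Delta$, and let $\mathcal P$ be the probability measures on $M$ with the weak topology. Fix $\alpha\ge0$, $\eta>0$ and integers
$$s>\tfrac d2+1,\qquad r\ge3s,\qquad p\ge d+4 .$$
Put
$$\varepsilon=\max\Big\{\frac4{p-1},\frac{3s\,9^s}{r}\Big\},\qquad \gamma=\frac{1+\varepsilon}2 .$$
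Thus $\gamma\downarrow\frac12$ as $r,p\to\infty$. Let $W$ be a cylindrical Wiener process on $L^2(m;TM)$. We study the Itô equation
$$d\rho=\alpha\Delta\rho\,dt-\eta A^s\big(A^r\rho-\rho^{-p}\big)dt-\operatorname{div}\big(\sqrt\rho\,\sigma\,dW\big).\tag{1}$$
The main case is $\sigma=\mathrm{Id}$. To treat $\mathbb R^d$, we allow any Borel field of symmetric endomorphisms of $TM$ with $|\sigma|\le1$ and $\int|\sigma^{-1}|^{1/2}dm<\infty$.

A *solution* is a continuous adapted $\mathcal P$-valued process $(\mu_t)_{t\ge0}$ with the following properties almost surely:

- $\mu_t=\rho_tm$ for $t>0$, with $\rho$ continuous and strictly positive on $(0,\infty)\times M$;
- $\int_0^T(\|\rho_t\|_{H^r}^2+\|\rho_t^{-p}\|_{L^1})\,dt<\infty$ for all $T$;
- for all $\phi\in C^\infty(M)$,

$$\mu_t(\phi)=\mu_0(\phi)-\int_0^t\!\!\int\Big[\rho_u(\alpha A+\eta A^{s+r})\phi-\eta\rho_u^{-p}A^s\phi\Big]dm\,du+\int_0^t\langle\sqrt{\rho_u}\,\sigma\nabla\phi,dW_u\rangle .\tag{2}$$

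**Theorem 1.**

**(a)** For every $\mu\in\mathcal P$, equation (1) has a pathwise unique strong solution with $\mu_0=\mu$. The solutions form a Feller, strong Markov process, with transition kernel $P_t$. For $\sigma=\mathrm{Id}$ its square field is $\Gamma$.

**(b)** For all $\mu,\nu\in\mathcal P$ and $0<t\le1$,
$$\operatorname{Ent}\big(P_t(\mu,\cdot)\,|\,P_t(\nu,\cdot)\big)\le Ct^{-2\gamma}\|\mu-\nu\|_{H^{-s}}^2\le C't^{-2\gamma}W_1(\mu,\nu)^2 .$$
In particular, $|P_tf(\mu)-P_tf(\nu)|\le Ct^{-\gamma}\|f\|_\infty W_1(\mu,\nu)$ for bounded Borel $f$.

**(c)** There is a unique invariant probability measure $\Pi$. It has full support, it is equivalent to every $P_t(\mu,\cdot)$ with $t>0$, and $\sup_\mu\|P_t(\mu,\cdot)-\Pi\|_{TV}\le Ce^{-ct}$ for some $c>0$.

**(d)** Let $\sigma=\mathrm{Id}$, $t_k\downarrow0$ and $\mu^k\to\mu$. For closed $\mathcal C\subset\mathcal P$,
$$\limsup_k2t_k\log P_{t_k}(\mu^k,\mathcal C)\le-W_2(\mu,\mathcal C)^2 .$$
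If $\mu\ll m$ and $\mathcal O$ is open, then
$$\liminf_k2t_k\log P_{t_k}(\mu^k,\mathcal O)\ge-W_2(\mu,\mathcal O)^2 .$$
For all nonempty open sets $\mathcal O,\mathcal O'$,
$$\lim_{t\downarrow0}2t\log\int_{\mathcal O'}P_t(\mu,\mathcal O)\,\Pi(d\mu)=-W_2(\mathcal O',\mathcal O)^2 .$$

By (d), the entropy in (b) is at least $c/t$ for small $t$ when $\mu\ne\nu$. So no exponent $\gamma<1/2$ is possible there.

**Theorem 2.** For every $d\ge1$ and $\gamma>1/2$ there is a strong Markov process on $\mathcal P_2(\mathbb R^d)$ that starts from every point, has $W_2$-continuous paths, and has square field $\Gamma$ on cylinder functions with $\phi_i\in C_c^\infty(\mathbb R^d)$. It satisfies the $W_1$-estimates of (b) for the Euclidean distance. It satisfies (c), with full support for the $W_2$-topology.

For the last theorem let $\sigma=\mathrm{Id}$, $\gamma<1$ and $T<\infty$.

**Theorem 3.**

**(a)** Let $b_t(x,\mu)\in T_xM$ be bounded and Borel. Equation (1) with the additional term $-\operatorname{div}(\rho_t\,b_t(\cdot,\mu_t))\,dt$ has a weak solution from every initial time and measure, unique in law. Its kernels satisfy
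$$\|P^b_{u,t}(\mu,\cdot)-P^b_{u,t}(\nu,\cdot)\|_{TV}\le C(t-u)^{-\gamma}W_1(\mu,\nu),\qquad 0\le u<t\le T,$$
where $C$ depends on $b$ only through $\|b\|_\infty$.

**(b)** Let $\alpha>0$. Let $\mathsf H(x,\xi,\mu)\in\mathbb R$ and $\beta(x,\xi,\mu)\in T_xM$ be Borel, Lipschitz in $\xi\in T_xM$ and bounded at $\xi=0$, uniformly in $(x,\mu)$. Let $G:\mathcal P\to C^1(M)$ be bounded and Borel. Then there is exactly one bounded Borel map $\mathcal U:[0,T]\times\mathcal P\to C^1(M)$ such that
$$\mathcal U(t,\mu)=\mathbb E^b_{t,\mu}\Big[e^{\alpha(T-t)\Delta}G(\mu_T)-\int_t^Te^{\alpha(u-t)\Delta}\,\mathsf H\big(\cdot,\nabla\mathcal U(u,\mu_u),\mu_u\big)du\Big],\tag{3}$$
where $b_t(x,\mu)=\beta(x,\nabla\mathcal U(t,\mu)(x),\mu)$. It satisfies
$$\|\mathcal U(t,\mu)-\mathcal U(t,\nu)\|_\infty\le C(T-t)^{-\gamma}W_1(\mu,\nu).$$

For $\beta=-\partial_\xi\mathsf H$, equation (3) is the mild master equation of a mean field game whose population is forced by (1). No monotonicity or continuity in $\mu$ is assumed. A player feels the common noise only through $\mu_t$, so the model differs from that of [11].

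The drift in (1) may have an arbitrarily small coefficient $\eta$, but it has high order and is not canonical. I do not claim that the process is reversible.

### 1.3 Method

In $H^{-s}$, the Itô correction for the difference of two solutions is bounded by a multiple of their squared Hellinger distance, and the drift absorbs it. A related absorption is used for porous medium equations in [14]. Positivity comes from a multiscale comparison with the deterministic gradient flow, combined with a barrier argument familiar from thin-film equations [22].

Smoothing uses coupling by change of measure, in the style of [17]. The obstacle is that the noise degenerates where $\rho$ is small. Lemma 5 overcomes it with an inequality that is uniform over all densities. Part (d) follows the weak convergence approach of [20], together with a normal cone argument showing that the singular drift disappears in the limit.

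## 2. Monotonicity

Let $(e_k)_{k\ge1}$ be the nonconstant orthonormal eigenfunctions of $A$, with eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$. Put $|w|_a^2=\sum_{k\ge1}\lambda_k^a\langle w,e_k\rangle^2$. Let $H$ be the Hilbert space of distributions of total mass zero with norm $\|w\|=|w|_{-s}$ and inner product $(\cdot,\cdot)$. For $w$ of mean zero, Sobolev embedding and interpolation give
$$\|w\|_{C^1}\le C|w|_s,\qquad\|w\|_{C^{2s+1}}\le C|w|_{3s},\qquad|w|_s^2\le C\|w\|\,|w|_r .\tag{4}$$
The first bound implies $\kappa:=\sup_x\sum_k\lambda_k^{-s}|\nabla e_k(x)|^2<\infty$. Hence
$$\|\mu-\nu\|\le\sqrt\kappa\,W_1(\mu,\nu),\qquad\|\operatorname{div}j\|\le\sqrt\kappa\,|j|(M)$$
for vector measures $j$. In particular, $\mathcal P$ is a compact convex subset of $1+H$, and $\|\cdot\|$ metrises its topology.

For $q\in L^2(m)$, the operator $g\mapsto\operatorname{div}(q\sigma g)$ from $L^2(m;TM)$ to $H$ has squared Hilbert–Schmidt norm
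$$\sum_k\lambda_k^{-s}\int q^2|\sigma\nabla e_k|^2dm\le\kappa\|q\|_{L^2}^2 .\tag{5}$$

Write $B(\rho)g=-\operatorname{div}(\sqrt\rho\,\sigma g)$. Equation (1) reads $d\rho=-\mathcal E'(\rho)dt+B(\rho)dW$, where $\mathcal E'$ is the $H$-gradient of the convex functional
$$\mathcal E(\rho)=\frac\alpha2|\rho|_{1-s}^2+\frac\eta2|\rho|_r^2+\eta\int\Phi(\rho)\,dm,\qquad\Phi(x)=\frac{x^{1-p}}{p-1}.$$
For two positive probability densities, with $h=\rho-\tilde\rho$, define
$$\mathcal D(\rho,\tilde\rho)=|h|_r^2+\int h\,(\tilde\rho^{-p}-\rho^{-p})\,dm .$$
For $a,b>0$ we have
$$(a-b)(b^{-p}-a^{-p})\ge\frac{(a-b)^2}{(a\vee b)(a\wedge b)^p},\qquad(\sqrt a-\sqrt b)^2\le\frac{(a-b)^2}{a\vee b}.\tag{6}$$
Distinguishing whether or not $(a\vee b)^p\le\eta/\kappa$, we get
$$\kappa(\sqrt a-\sqrt b)^2\le\eta(a-b)(b^{-p}-a^{-p})+C(a-b)^2.$$
Also $C\|h\|_{L^2}^2\le\eta|h|_r^2+C_0\|h\|^2$ for some $C_0$. By (5),
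$$\|B(\rho)-B(\tilde\rho)\|_{HS}^2\le\eta\,\mathcal D(\rho,\tilde\rho)+C_0\|h\|^2 .$$

Take two solutions with the same noise. Apply Itô's formula to $\lambda_k^{-s}\langle h_t,e_k\rangle^2$ and sum over $k$. The sums converge on time intervals bounded away from zero, by the definition of a solution. The drift contributes at most $-2\eta\mathcal D$. Using continuity at time zero, we obtain on $[0,\infty)$
$$d\|h\|^2\le\big(C_0\|h\|^2-\eta\mathcal D(\rho,\tilde\rho)\big)dt+dN .\tag{7}$$
Here and below $N$ denotes a martingale; in (7), $d\langle N\rangle\le C\,dt$. Thus $e^{-C_0t}\|h_t\|^2$ is a supermartingale, and
$$\mathbb P\Big(\sup_{t\le T}\|h_t\|^2>a\Big)\le e^{C_0T}\|h_0\|^2/a .\tag{8}$$
This proves pathwise uniqueness.

Let $\mathcal S$ be the set of smooth strictly positive probability densities. For $z\in\mathcal S$, the same calculation gives
$$d\|\rho-z\|^2\le\big(2\mathcal E(z)+\kappa\big)dt+2(\rho-z,B(\rho)dW),\tag{9}$$
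$$d\|\rho-z\|^2\le\big(C_z-2\eta\mathcal D(z,\rho)\big)dt+2(\rho-z,B(\rho)dW).\tag{10}$$
For (9), use that $\mathcal E$ is convex and nonnegative. For (10), add and subtract $\mathcal E'(z)\in H$. Since $(1-x)x^{-p}\ge\frac12x^{-p}-2^p$, taking $z=1$ in (10) gives
$$\mathbb E\int_0^T\big(|\rho_t|_r^2+\|\rho_t^{-p}\|_{L^1}\big)dt\le C_T,\tag{11}$$
uniformly in the initial measure.

## 3. Existence and positivity

A *feedback* is a bounded, progressively measurable family $v_t(\mu)\in C(M;TM)$ that is uniformly Lipschitz in $\mu\in(\mathcal P,\|\cdot\|)$. The *controlled equation* is (1) with $dW$ replaced by
$$d\tilde W=dW+\sqrt{\rho_t}\,\sigma v_t(\mu_t)\,dt.$$
This shift is bounded in $L^2(m;TM)$. By Girsanov's theorem, a controlled solution on $[0,T]$ solves (1) under an equivalent measure $\mathbb Q$, and
$$\operatorname{Ent}(\mathbb P|\mathbb Q)=\frac12\,\mathbb E\int_0^T\!\!\int|\sigma v_t(\mu_t)|^2d\mu_t\,dt .\tag{12}$$

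**Proposition 4.** For every $\mu\in\mathcal S$ and every feedback, the controlled equation has a solution on the given stochastic basis. If $v=0$, then
$$Y_T=\sup_{0<t\le T}\sqrt t\,\Big(|\rho_t|_s+(\min\rho_t)^{-1/p}\Big)$$
satisfies $\mathbb P(Y_T>R)\le C_T/R$, uniformly in $\mu$.

**Proof.** Constants may depend on $T$ and $\sup|v|$, but not on $\mu$ or on the truncation level $n$.

*Step 1: truncation.* Let $\Phi_n$ equal $\Phi$ on $[1/n,\infty)$, extended to the left by its tangent line. It is convex, nonnegative and decreasing. Define $\mathcal E_n\le\mathcal E$ with $\Phi_n$ in place of $\Phi$. Let $q_n(X)$ be the projection of $\sqrt{X\vee n^{-1}}$ onto the unit ball of $L^2(m)$. Extend $v$ to $1+H$ using the nearest-point projection onto $\mathcal P$. Consider
$$dX=-\mathcal E_n'(X)\,dt-\operatorname{div}\big(q_n(X)^2\sigma^2v_t(X)\big)dt-\operatorname{div}\big(q_n(X)\sigma\,dW\big),\qquad X_0=\mu .$$

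The last two coefficients take values in $H$ and in the Hilbert–Schmidt operators, respectively. They are bounded uniformly in $n$, and for fixed $n$ they are Lipschitz for the $L^2$ norm. Any multiple of $\|h\|_{L^2}^2$ is bounded by $\eta|h|_r^2$ plus a multiple of $\|h\|^2$. So the equation for $X-1$ is hemicontinuous, weakly monotone, coercive and of linear growth in the triple $V\subset H\subset V^*$, where $V=\{w\in H:|w|_r<\infty\}$. By the Krylov–Rozovskii theorem, it has a unique solution in $C([0,T];H)\cap L^2(0,T;V)$, and Itô's formula holds for the squared norm [15, Theorems 4.2.4 and 4.2.5].

*Step 2: comparison with the deterministic flow.* Let $S_t$ be the gradient flow of $\mathcal E_n$ on $1+H$. It is a continuous contraction semigroup and satisfies (see [16])
$$\|S_tx-z\|^2+2t\,\mathcal E_n(S_tx)\le\|x-z\|^2+2t\,\mathcal E_n(z).\tag{13}$$
Put $\zeta(u,t)=\|X_t-S_{t-u}X_u\|$ for $u\le t$. Monotonicity of $\mathcal E_n'$ gives, in the variable $t$,
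$$d\zeta^2\le(\kappa+C\zeta)\,dt+dN,\qquad d\langle N\rangle\le4\kappa\zeta^2dt.$$
By Itô's formula and induction, $\mathbb E\zeta(u,t)^{2k}\le C_k(t-u)^k$ for all $k\ge1$.

The function $\zeta$ is continuous. Since $S$ is a contraction, $\zeta(u,t)\le\zeta(u,u')+\zeta(u',t)$ for $u\le u'\le t$. Kolmogorov's dyadic chaining argument therefore applies. It gives a random variable $Z\ge1$ with $\mathbb EZ\le C$ and
$$\zeta(u,t)\le Z(t-u)^{3/8},\qquad0\le u\le t\le T .$$

*Step 3: regularity at every time.* This step and the next are pathwise. Fix $t\in(0,T]$ and put
$$\delta_j=2^{-j}t,\qquad t_j=t-\delta_j,\qquad y_j=S_{\delta_j}X_{t_{j-1}}\quad(j\ge1),\qquad L^2=Z^2+\mathcal E_n(y_1).$$
Since $y_1=S_{t/2}\mu$, inequality (13) with $z=\mu$ and with $z=1$ gives
$$L^2\le Z^2+\min\{\mathcal E(\mu),C/t\}.\tag{14}$$
We have $\|X_{t_j}-y_j\|\le Z\delta_j^{3/8}$, so $y_j\to X_t$ in $1+H$. Apply (13) with $x=X_{t_j}$, $z=y_j$ and time $\delta_j/2$:
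$$\|y_{j+1}-y_j\|^2+\delta_j\mathcal E_n(y_{j+1})\le Z^2\delta_j^{3/4}+\delta_j\mathcal E_n(y_j).$$
Summing the energy increments, and then using this inequality again, we get
$$\mathcal E_n(y_j)\le CL^2\delta_j^{-1/4},\qquad\|y_{j+1}-y_j\|\le CL\delta_j^{3/8},\qquad|y_{j+1}-y_j|_r\le CL\delta_j^{-1/8}.$$
By (4), $|y_{j+1}-y_j|_s\le CL\delta_j^{1/8}$. Since $|y_1|_s\le CL$, it follows that
$$|X_t-y_j|_s\le CL\delta_j^{1/8},\qquad|y_j|_s+|X_t|_s\le CL .\tag{15}$$

*Step 4: a lower bound.* Let $\ell\in(0,1]$ with $L\ell\ge1/n$, and suppose $\min X_t\le L\ell$. Take the least $j\ge1$ with $\delta_j\le\ell^8$. Then $\mathcal E_n(y_j)\le CL^2\ell^{-2}$. By (15) and (4), $y_j\le CL\ell$ on a ball of radius $\ell$. Hence
$$c\,\ell^d(L\ell)^{1-p}\le\mathcal E_n(y_j)\le CL^2\ell^{-2}.$$
Since $p\ge d+4$, this forces $\ell^{-1}\le CL^{p+1}$. That is false for $\ell=c_1L^{-p-1}$ with $c_1$ small. Therefore
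$$\min X_t>c_1L^{-p}\quad\text{whenever}\quad c_1L^{-p}\ge1/n .\tag{16}$$

*Step 5: removing the truncation.* By (14) and (15), each path of $X$ is bounded in $C^1(M)$. It is also continuous in $1+H$, so it is jointly continuous in $(t,x)$. Let $\tau_n$ be the first time at which $\min X_t\le1/n$. Up to $\tau_n$, the process solves the controlled equation and all higher truncations. By uniqueness for the truncated equations, these solutions are consistent.

For large $n$, (14) and (16) give $\tau_n>T$ on the event $\{Z^2+\mathcal E(\mu)\le(c_1n)^{2/p}\}$. The probability of this event tends to one, so we obtain a global solution. On the same event, (14)–(16) give $Y_T\le CZ$. The tail bound follows from $\mathbb EZ\le C$. ∎

**Proof of Theorem 1(a).** Choose $\mu^k\in\mathcal S$ with $\mu^k\to\mu$. By (8), the solutions converge in probability in $C([0,T];\mathcal P)$. The variables $Y_T^k$ are tight. So the limit has $Y_T<\infty$ almost surely, and it has a continuous positive density for $t>0$.

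Bounded sets of $C^1(M)$ are relatively compact in $C(M)$. Hence $\rho^k\to\rho$ and $1/\rho^k\to1/\rho$ in probability, uniformly on $[\delta,T]\times M$ for every $\delta>0$. Thus (2) holds between any two positive times. Fatou's lemma preserves (11), so we may let the first time tend to zero.

The solution is adapted to $W$, and by construction its law does not depend on the stochastic basis. Estimate (8) gives the Feller property. For a bounded stopping time $\tau$, apply (8) conditionally to $\mu_{\tau+\cdot}$ and to solutions restarted from finitely valued approximations of $\mu_\tau$. This gives the strong Markov property. Finally, (2) yields
$$d\langle\mu(\phi),\mu(\chi)\rangle_t=\mu_t(\sigma\nabla\phi\cdot\sigma\nabla\chi)\,dt,\tag{17}$$
which identifies the square field. ∎

## 4. Smoothing and ergodicity

The next inequality requires no quantitative lower bound on either density.

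**Lemma 5.** There is $K_0$ with the following property. Let $K\ge K_0$, and let $\rho,\tilde\rho\in H^r$ be strictly positive probability densities. Then, with $h=\rho-\tilde\rho$,
$$K\|h\|^2\le\mathcal D(\rho,\tilde\rho)+K^{1+\varepsilon}I,\qquad I:=\int|\sigma\nabla A^{-s}h|^2\tilde\rho\,dm .$$

**Proof.** We first show that a smooth function which is small on an arbitrary Borel set $G$ has small derivatives there. Let $w\in C^2(M)$ and $w_\delta=(-\delta)\vee w\wedge\delta$. Then
$$\int_{\{|w|\le\delta\}}|\nabla w|^2dm=\int w_\delta\,Aw\,dm\le\delta\|Aw\|_\infty .$$
If $\|w\|_{C^2}\le C$, Chebyshev's inequality now gives $\int_G|\nabla w|^2\le C\delta+C\delta^{-2}\int_Gw^2$. Optimising in $\delta$,
$$\int_G|\nabla w|^2dm\le C\Big(\int_Gw^2dm\Big)^{1/3}.$$

Choose finitely many smooth vector fields $V_i$ spanning every tangent space. The operator $A^s$ is a finite sum, with smooth coefficients, of products $V_{i_1}\cdots V_{i_j}$ with $1\le j\le2s$. Apply the last inequality successively to $w=V_{i_1}\cdots V_{i_j}\phi$ for $j=1,\dots,2s-1$. We obtain, with $C$ independent of $G$,
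$$\int_G(A^s\phi)^2dm\le C\Big(\int_G|\nabla\phi|^2dm\Big)^{\theta},\qquad\theta=3^{1-2s},\quad\text{if }\|\phi\|_{C^{2s+1}}\le1 .\tag{18}$$

Suppose now that the inequality of the lemma fails for some $K\ge1$. Put $f=h/\|h\|$ and $\psi=A^{-s}f$. Then $|\psi|_s=1$ and $|\psi|_{2s+r}^2\le K$. Interpolation gives $|\psi|_{3s}\le K^{s/(s+r)}$. By (4),
$$\|\psi\|_{C^{2s+1}}\le CL,\qquad L:=K^{s/r}.$$
In particular $\|f\|_\infty\le CL$. Since $\mathcal P$ is bounded, also $\|h\|_\infty\le CL$. Put $\tau=K^{-\varepsilon/4}$ and cover $M$ by three sets.

- On $G=\{\tilde\rho\ge\tau,\ |\sigma^{-1}|\le1/\tau\}$ we have $\int_G|\nabla\psi|^2\le\tau^{-3}K^{-\varepsilon}=\tau$. By (18), $\int_Gf^2\le CL^2\tau^\theta$.
- The set $\{|\sigma^{-1}|>1/\tau\}$ has measure at most $C\tau^{1/2}$. It contributes at most $CL^2\tau^{1/2}$ to $\int f^2$.
- On $\{\tilde\rho<\tau\}$ we have $\rho\vee\tilde\rho\le CL$. So (6) gives $h^2\le CL\tau^p\,h(\tilde\rho^{-p}-\rho^{-p})$ there. This set contributes at most $CL\tau^pK\le CL\tau$, because $(p-1)\varepsilon\ge4$.

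Since $\|f\|=1$ and $\varepsilon\theta/4\ge9s/(4r)$, we conclude that
$$\lambda_1^s\le\int f^2dm\le CK^{2s/r-\varepsilon\theta/4}\le CK^{-s/(4r)} .$$
This is impossible for large $K$. ∎

**Proof of Theorem 1(b).** First let $\mu,\nu\in\mathcal S$, and fix $t<t'\le2$. For $u\le t$ put
$$K_u=\frac{c_0}{t'-u},\qquad\Lambda_u=\eta K_u^{1+\varepsilon}.$$
Since $K_u\ge c_0/2$, we can choose $c_0$, independently of $t$ and $t'$, so that $K_u\ge K_0$ and
$$C_0+\frac{\Lambda_u'}{\Lambda_u}=C_0+\frac{(1+\varepsilon)K_u}{c_0}\le\eta K_u .$$

Let $\rho$ solve (1) from $\mu$. Let $\tilde\rho$ solve the controlled equation on $[0,t]$ from $\nu$, with feedback
$$v_u(\tilde\mu)=\Lambda_u\nabla A^{-s}(\mu_u-\tilde\mu).$$
This is admissible by (4). The control adds $-2\Lambda_uI_u\,du$ to the right side of (7). By Lemma 5,
$$d\big(\Lambda_u\|h_u\|^2\big)\le-\Lambda_u^2I_u\,du+\Lambda_u\,dN_u .$$
Taking expectations and using (12),
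$$\Lambda_t\,\mathbb E\|h_t\|^2+2\operatorname{Ent}(\mathbb P|\mathbb Q)\le\Lambda_0\|\mu-\nu\|^2\le Ct^{-2\gamma}\|\mu-\nu\|^2 .$$

Let $f$ be Lipschitz on $(\mathcal P,\|\cdot\|)$. The entropy inequality gives
$$P_tf(\mu)\le\mathbb Ef(\tilde\mu_t)+\operatorname{Lip}(f)\,\mathbb E\|h_t\|\le\log P_te^f(\nu)+\operatorname{Ent}(\mathbb P|\mathbb Q)+\operatorname{Lip}(f)\,\mathbb E\|h_t\| .$$
As $t'\downarrow t$ we have $\Lambda_t\to\infty$, so the last term vanishes. Hence
$$P_tf(\mu)-\log P_te^f(\nu)\le Ct^{-2\gamma}\|\mu-\nu\|^2.$$
By the Feller property and uniform approximation, this holds for all $\mu,\nu\in\mathcal P$ and all continuous $f$. The supremum of the left side over $f$ is the relative entropy. Pinsker's inequality gives the Lipschitz estimate. ∎

**Proof of Theorem 1(c).** The Bretagnolle–Huber inequality states that $\sup_E|P(E)-Q(E)|\le1-\frac12e^{-\operatorname{Ent}(P|Q)}$. With (b), it shows that $P_1$ is a strict contraction in total variation. This gives $\Pi$ and the exponential convergence. By (b) and the Markov property, for each $t>0$ the measures $P_t(\mu,\cdot)$ are mutually equivalent. So they are equivalent to $\Pi$.

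For the support, fix $z\in\mathcal S$ and $K\ge K_0$. Solve the controlled equation from $z$ with feedback $v(\tilde\mu)=\eta K^{1+\varepsilon}\nabla A^{-s}(z-\tilde\mu)$. For $h=z-\tilde\rho$, inequality (10) and Lemma 5 give
$$d\|h\|^2\le\big(C_z-\eta|h|_r^2-\eta K\|h\|^2\big)dt+dN .$$
By (4), $\mathbb E\int_0^1\|h_t\|_\infty^2dt\le C_z'K^{-1/2}$. Given $\delta>0$, take $K$ large. Then $\|h_t\|_\infty<\delta$ with positive probability for some $t\in(0,1]$. By equivalence of measures,
$$\Pi\{\rho:\|\rho-z\|_\infty<\delta\}>0 .\tag{19}$$
Since $\mathcal S$ is dense, $\Pi$ has full support. ∎

## 5. Short-time asymptotics

In this section $\sigma=\mathrm{Id}$. We use the Benamou–Brenier formula [18, 19]: $W_2(X_0,X_1)^2$ is the minimum of the action $\int_0^1\!\int|v_t|^2dX_t\,dt$ over solutions of $\partial_tX+\operatorname{div}(vX)=0$ with these endpoints.

A singular drift could survive in the short-time limit as a reflection at the boundary of $\mathcal P$. The following deterministic lemma excludes this.

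**Lemma 6.** Let $X^k\in C([0,1];\mathcal P)$, and let $v^k$ be Borel vector fields with $\int_0^1\!\int|v^k_t|^2dX_t^k\,dt\le a$. Put $f^k=-\operatorname{div}(v^kX^k)$ and
$$R_k(z)=\sup_{u\le t}\Big\{\|X^k_t-z\|^2-\|X_u^k-z\|^2-2\int_u^t(f^k_\tau,X^k_\tau-z)\,d\tau\Big\}.$$
Suppose $R_k(z)\to0$ for all $z$ in a dense subset of $\mathcal P$. Then, along a subsequence, $X^k\to X$ uniformly and $v^kX^kdt\rightharpoonup vX\,dt$. The pair $(X,v)$ solves the continuity equation and has action at most $a$.

**Proof.** The $f^k$ are bounded in $L^2(0,1;H)$. So the functions $R_k$ are equi-Lipschitz, and they tend to zero uniformly on $\mathcal P$. Taking $z=X_u^k$ gives
$$\|X_t^k-X_u^k\|^2\le C\sqrt{t-u}+\sup R_k.$$
Hence a subsequence converges uniformly to a continuous curve $X$. By compactness and lower semicontinuity of the action [18, Theorem 5.4.4], we may assume $v^kX^kdt\rightharpoonup vX\,dt$, with action at most $a$. Then $f^k\rightharpoonup f=-\operatorname{div}(vX)$ in $L^2(0,1;H)$, and
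$$\|X_t-z\|^2\le\|X_u-z\|^2+2\int_u^t(f_\tau,X_\tau-z)\,d\tau\qquad(u\le t,\ z\in\mathcal P).$$

Taking $z=X_u$ yields $\|X_t-X_u\|\le2\int_u^t\|f_\tau\|d\tau$, so $X$ is absolutely continuous in $1+H$. Let $t$ be a point of differentiability of $X$ and a Lebesgue point of $f$. Then $n=f_t-\dot X_t$ satisfies
$$(n,z-X_t)\le0\qquad\text{for all }z\in\mathcal P .$$
Taking $z=X_{t\pm\delta}$ and letting $\delta\to0$ gives $(n,\dot X_t)=0$.

Taking Dirac masses for $z$ shows that $w=A^{-s}n\in C^1(M)$ attains its maximum at every point of $\operatorname{supp}X_t$. Thus $\nabla w=0$ there, and
$$(n,f_t)=\int\nabla w\cdot v_t\,dX_t=0.$$
Therefore $\|n\|^2=0$, which is the continuity equation. ∎

**Proof of Theorem 1(d).** Work with the filtration of $W$, and let $(\mu_t)$ start from $\mu^k$. Suppose that $\mathbb Q_k\ll\mathbb P$ and that $W-\int g^k\,dt$ is a $\mathbb Q_k$-Wiener process on $[0,t_k]$. For $u\in[0,1]$ put
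$$X_u^k=\mu_{t_ku},\qquad v_u^k=\frac{t_k\,g^k_{t_ku}}{\sqrt{\rho_{t_ku}}}.$$
The action of this pair is $a_k=t_k\int_0^{t_k}\|g^k_t\|_{L^2}^2dt$.

By (9), for $z\in\mathcal S$, the quantity $R_k(z)$ is at most $(2\mathcal E(z)+\kappa)t_k$ plus the oscillation of a $\mathbb Q_k$-martingale with bracket at most $Ct_k$. Fix a dense sequence $(z_i)$ in $\mathcal S$. Then
$$\bar R_k:=\sum_i2^{-i}\big(1\wedge R_k(z_i)\big)\to0\quad\text{in }\mathbb Q_k\text{-probability}.\tag{20}$$

*Upper bound.* Suppose that $-2t_k\log P_{t_k}(\mu^k,\mathcal C)\le a'<a$ along a subsequence. Let $\mathbb Q_k=\mathbb P(\cdot\,|\,\mu_{t_k}\in\mathcal C)$. Martingale representation and Girsanov's theorem provide the Föllmer drift $g^k$ of $\mathbb Q_k$, which satisfies
$$\tfrac12\,\mathbb E_{\mathbb Q_k}\int_0^{t_k}\|g^k_t\|_{L^2}^2dt\le\operatorname{Ent}(\mathbb Q_k|\mathbb P)=-\log P_{t_k}(\mu^k,\mathcal C).$$
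Hence $\mathbb Q_k(a_k\le a)\ge1-a'/a$. By (20), we can choose one sample path for each large $k$ such that $a_k\le a$, $X_1^k\in\mathcal C$ and $\bar R_k\to0$. Lemma 6 gives $W_2(\mu,\mathcal C)^2\le a$. This proves the upper bound.

*Lower bound.* Let $\mu\ll m$ and $\nu\in\mathcal O$. Let $(\nu_t,w_t)$ be a geodesic from $\mu$ to $\nu$ with its velocity field, so that $|w_t|\le\operatorname{diam}M$. Put $\nu_t^\delta=e^{-\delta A}\nu_t$. Let $j_t^\delta$ be the image of $w_t\nu_t$ under the Hodge heat semigroup at time $\delta$.

The divergence intertwines the two heat semigroups, so $(\nu^\delta,j^\delta)$ solves the continuity equation. If $\operatorname{Ric}\ge-c$, semigroup domination [21] gives $|j_t^\delta|\le e^{c\delta}e^{-\delta A}(|w_t|\nu_t)$. The field $v=j^\delta/\nu^\delta$ is bounded and Lipschitz in space, uniformly in time. It satisfies
$$|v|\le e^{c\delta}\operatorname{diam}M,\qquad\int_0^1\!\!\int|v_t|^2d\nu_t^\delta\,dt\le e^{2c\delta}W_2(\mu,\nu)^2 .$$

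Let $X$ be the unique solution of the continuity equation with field $v$ and $X_0=\mu$. The curves $X$ and $\nu^\delta$ are transported by the same flow. So their total variation distance is at most $\|\mu-e^{-\delta A}\mu\|_{L^1}$, which tends to zero because $\mu\ll m$. For small $\delta$, therefore, $X_1\in\mathcal O$, and the action $a$ of $(X,v)$ is at most $W_2(\mu,\nu)^2+o(1)$.

Define $\mathbb Q_k$ by Girsanov's theorem with $g^k_t=t_k^{-1}\sqrt{\rho_t}\,v_{t/t_k}$, so that $v^k=v$. By Lemma 6, every sequence of sample paths with $\bar R_k\to0$ converges to $X$. By (20), $X^k\to X$ in $\mathbb Q_k$-probability. Thus
$$\mathbb Q_k(X_1^k\in\mathcal O)\to1,\qquad2t_k\operatorname{Ent}(\mathbb Q_k|\mathbb P)=\mathbb E_{\mathbb Q_k}a_k\to a .$$
The inequality $-\mathbb Q(E)\log\mathbb P(E)\le\operatorname{Ent}(\mathbb Q|\mathbb P)+\log2$ now gives $\liminf2t_k\log P_{t_k}(\mu^k,\mathcal O)\ge-a$. Let $\delta\to0$ and optimise over $\nu$.

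*The stationary formula.* The upper bound follows from the compactness of $\overline{\mathcal O'}$. For the lower bound, take an absolutely continuous $\mu\in\mathcal O'$ and $\delta>0$. The sequential bound just proved implies
$$2t\log P_t(\mu',\mathcal O)\ge-W_2(\mu,\mathcal O)^2-\delta$$
for all small $t$ and all $\mu'$ in a neighbourhood of $\mu$ contained in $\mathcal O'$. This neighbourhood has positive $\Pi$-measure. Such $\mu$ are dense in $\mathcal O'$, so the formula follows. ∎

## 6. Euclidean space

**Proof of Theorem 2.** Let $M=\mathbb R^d/\mathbb Z^d$, and take $r,p$ large enough for the given $\gamma$. Let $\mathcal N$ be the standard normal distribution function and $\mathsf g$ the standard Gaussian measure on $\mathbb R^d$. Define
$$\iota(x)=(\mathcal N(x_i))_{i\le d}\in(0,1)^d\subset M,\qquad\sigma(\iota(x))=\operatorname{diag}(\mathcal N'(x_i)),$$
and put $\sigma=0$ elsewhere. Then $\iota$ is injective and $1$-Lipschitz, and $\iota_\#\mathsf g=m$. Also $|\sigma|\le1$ and $\int|\sigma^{-1}|^{1/2}dm\le d\int\sqrt{\mathcal N'}\,dx<\infty$.

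Given $\hat\mu\in\mathcal P_2(\mathbb R^d)$, solve (1) from $\mu=\iota_\#\hat\mu$. Put $\hat\mu_0=\hat\mu$ and $\hat\mu_t=(\rho_t\circ\iota)\,\mathsf g$ for $t>0$. This process takes values in $\mathcal P_2(\mathbb R^d)$ and is $W_2$-continuous for $t>0$. Since $\nabla(\phi\circ\iota)=(\sigma\nabla\phi)\circ\iota$, formula (17) gives the Euclidean square field.

The strong Markov property and the estimates in (b) and (c) transfer through $\iota$. Full support follows from (19), because the measures $(z\circ\iota)\mathsf g$ with $z\in\mathcal S$ are $W_2$-dense.

It remains to prove $W_2$-continuity at $t=0$. Weak continuity holds because $\mu$ is carried by the open set $(0,1)^d$. So it suffices to prove uniform integrability of second moments.

For $\ell\in(0,1)$ let $z=(1-\ell)e^{-\ell^2A}\mu+\ell$. Then $\|z-\mu\|\le C\ell$ and $\mathcal E(z)\le C\ell^{-n}$, where $n=2r+2s+p$. By (9) and Doob's inequality,
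$$\mathbb E\sup_{u\le t}\|\mu_u-\mu\|^2\le C\big(\ell^2+t\ell^{-n}+\sqrt t\big).$$
Take $\ell=t^{1/(n+2)}$. Mollifying Lipschitz test functions gives $W_1(\mu,\nu)\le C\|\mu-\nu\|^{1/s}$ on the torus. By the Borel–Cantelli lemma along $t=2^{-j}$, and since $Y_1<\infty$, there is $a\in(0,1)$ such that almost surely, for all small $t$,
$$W_1(\mu_t,\mu)\le t^a,\qquad\|\rho_t\|_\infty\le1/t .$$

Fix a coordinate $i$ and put $V(y)=-\log\operatorname{dist}(y_i,\mathbb Z)$. Then $V\circ\iota$ is comparable to $1+x_i^2$. Let $V_R=(V-R)_+$ for $R>0$, and let $l=\log(1/t)$. We have
$$V_R\le\tfrac4a\big(V_R\wedge\tfrac{al}2\big)+(V-2l)_+ .$$
The function $V_R\wedge\frac{al}2$ is $e^Rt^{-a/2}$-Lipschitz, and $\int(V-2l)_+dm\le2t^2$. Therefore
$$\limsup_{t\to0}\mu_t(V_R)\le\tfrac4a\,\mu(V_R).$$
The right side tends to zero as $R\to\infty$, which is the required uniform integrability. ∎

## 7. Measurable interactions and mean field games

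**Proof of Theorem 3(a).** The additional drift equals $B(\rho)(\sqrt\rho\,b)$, and $\|\sqrt\rho\,b\|_{L^2}\le\|b\|_\infty$. So Girsanov's theorem and Theorem 1(a) give weak existence and uniqueness in law. They also give
$$P^b_{u,t}f(\mu)=\mathbb E_{u,\mu}[R_{u,t}f(\mu_t)],$$
where $R_{u,t}$ is the Girsanov density and the expectation refers to (1). Since $R$ is multiplicative, these kernels satisfy the Chapman–Kolmogorov equation.

For $\delta\le1$ and bounded Borel $f$, define the seminorm
$$[f]=\inf\big\{\operatorname{Lip}(f')+\delta^{-1/2}\|f''\|_\infty:\ f=f'+f''\big\},$$
where $\operatorname{Lip}$ refers to $\|\cdot\|$.

Two solutions of (1) with the same initial value and independent noises satisfy $\mathbb E\|\mu_\delta-\mu'_\delta\|^2\le2\kappa\delta$, by monotonicity and (5). Hence $\operatorname{Var}f(\mu_\delta)\le C\delta[f]^2$. Also $\mathbb E(R_{u,u+\delta}-1)^2\le C\delta$. By the Cauchy–Schwarz inequality,
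$$\|(P^b_{u,u+\delta}-P_\delta)f\|_\infty\le C\delta[f].\tag{21}$$
Theorem 1(b), together with $\gamma\ge1/2$ for the case $i=0$, gives
$$[P_{i\delta}f]\le C((i+1)\delta)^{-\gamma}\|f\|_\infty,\qquad0\le i\delta\le1 .\tag{22}$$

Let $\|f\|_\infty\le1$, $t-u\le1$, $\delta=(t-u)/n$ and $f_k=P^b_{t-k\delta,t}f$. Then
$$f_k=P_{k\delta}f+\sum_{l<k}P_{(k-1-l)\delta}\,(f_{l+1}-P_\delta f_l).$$
By (21) and (22),
$$[f_k]\le C((k+1)\delta)^{-\gamma}+C\delta\sum_{l<k}((k-l)\delta)^{-\gamma}[f_l].$$
Since $\gamma<1$, the finite number $Q=\max_{k\le n}((k+1)\delta)^\gamma[f_k]$ satisfies $Q\le C+C(t-u)^{1-\gamma}Q$.

If $t-u$ is small, it follows that $[P^b_{u,t}f]\le C(t-u)^{-\gamma}$ for every $n$. Letting $n\to\infty$ shows that $P^b_{u,t}f$ is a uniform limit of $C(t-u)^{-\gamma}$-Lipschitz functions. The Chapman–Kolmogorov equation extends the estimate to all $u<t\le T$. ∎

**Proof of Theorem 3(b).** Let $\Psi\mathcal U$ be the right side of (3), and write $\|\mathcal U\|_t=\sup_\mu\|\mathcal U(t,\mu)\|_{C^1}$. On $[0,T]$ the heat semigroup is bounded on $C^1$, and it maps $L^\infty$ to $C^1$ with norm at most $Ct^{-1/2}$. Hence $\|\mathcal U\|_t\le Re^{\lambda(T-t)}$ for all $t$ implies
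$$\|\Psi\mathcal U\|_t\le C+C\lambda^{-1/2}Re^{\lambda(T-t)} .$$
Fix $\lambda$ large. For all large $R$, the set $\mathcal B_R$ of Borel maps satisfying this bound is then invariant under $\Psi$.

Let $\mathcal U,\mathcal U'\in\mathcal B_R$ satisfy $\|\mathcal U-\mathcal U'\|_t\le ae^{\lambda'(T-t)}$ for all $t$. Their drifts differ by at most $Cae^{\lambda'(T-u)}$ at time $u$. By Girsanov's theorem and Pinsker's inequality, the two path laws started from $(t,\mu)$ differ in total variation by at most
$$C\Big(\int_t^Ta^2e^{2\lambda'(T-u)}du\Big)^{1/2}\le C(\lambda')^{-1/2}ae^{\lambda'(T-t)} .$$
The expression inside the expectation in (3) is bounded in $C^1$ by a constant $C_R$. Replacing $\mathcal U$ by $\mathcal U'$ changes it by at most $C(\lambda')^{-1/2}ae^{\lambda'(T-t)}$. Thus
$$\|\Psi\mathcal U-\Psi\mathcal U'\|_t\le C_R'(\lambda')^{-1/2}ae^{\lambda'(T-t)} .$$

For large $\lambda'$, the map $\Psi$ is therefore a contraction on $\mathcal B_R$ for the norm $\sup_te^{-\lambda'(T-t)}\|\cdot\|_t$. Any two bounded solutions lie in a common $\mathcal B_R$, so existence and uniqueness follow. Applying part (a) to (3), and using $\gamma<1$, gives the Lipschitz estimate. ∎
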